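# An elementary proof of the return times theorem for all p, q > 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demeter proved the return times theorem for $L^p\times L^q$ with $1/p+1/q<3/2$ by time-frequency analysis. We give a short proof that uses no time-frequency analysis. It works for all $p,q>1$.

## 1. Introduction

A *system* is a Lebesgue probability space with an invertible measure preserving transformation. Let $\mathrm{RT}(p,q)$ denote the following statement.

> For every system $(X,\mu,\tau)$ and every $f\in L^p(X)$ there is a set $X_0$ of full measure such that, for every $x\in X_0$, every system $(Y,\nu,\sigma)$ and every $g\in L^q(Y)$, the averages $\frac1N\sum_{n=1}^N f(\tau^nx)g(\sigma^ny)$ converge for $\nu$-almost every $y$.

**Known results.** Bourgain [B] proved $\mathrm{RT}(\infty,\infty)$; other proofs are in [BFKO, Ru, K]. Hölder's inequality extends this to $1/p+1/q\le1$. Assani, Buczolich and Mauldin [ABM] showed that $\mathrm{RT}(1,1)$ fails. Demeter, Lacey, Tao and Thiele [DLTT] proved the case $p>1$, $q\ge2$. The best previous range is Demeter's [D1]: $p,q>1$ and $1/p+1/q<3/2$.

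Demeter's proof uses the wave packet discretization of [DLTT], tree selection, variation-norm estimates for trees, and an $L^q$ multi-frequency maximal multiplier theorem, due to Demeter [D2] and Nazarov, Oberlin and Thiele [NOT]. Oberlin [O] treats a Walsh model. I know of no other proof of this range.

**What is new.** The proof below needs none of those tools, and it removes the restriction $1/p+1/q<3/2$.

**Theorem.** *$\mathrm{RT}(p,q)$ holds for all $1<p,q\le\infty$. Moreover, for $1<p,q<\infty$,*

$$\Big\|\sup_{Y}\sup_{\|g\|_{L^q(Y)}=1}\Big\|\sup_N\frac1N\sum_{n=1}^N|f(\tau^nx)g(\sigma^ny)|\Big\|_{L^q_y}\Big\|_{L^p_x}\lesssim_{p,q}\|f\|_{L^p(X)},\tag{1}$$

$$\Big\|\sup_{\|g\|_{L^q(\mathbb R)}=1}\Big\|\sup_{r>0}\frac1{2r}\int_{-r}^r|f(x+y)g(z+y)|\,dy\Big\|_{L^q_z}\Big\|_{L^p_x}\lesssim_{p,q}\|f\|_{L^p(\mathbb R)}.\tag{2}$$

This contains Theorems 1.3, 1.4 and 1.5 of [D1]. As in [D1], Bourgain's $\mathrm{RT}(\infty,\infty)$ supplies convergence on a dense class. It is not used for (1) or (2). Our argument relies on positivity, so it does not cover the singular integral results of [DLTT].

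**The idea.** Let $f$ be an indicator function of density at most $\delta$ around $x$. We want the maximal operator acting on $g$ to have norm about $\delta$. For a $g$ fixed in advance, this follows from the Fefferman–Stein inequality. The difficulty is that $g$ may depend on $x$.

Expanding a high moment of the adjoint shows that it suffices to test on *products of translates of $f$ itself*, and these can be listed in advance. This handles $R^{O(1)}$ scales at a cost of only $R^\varepsilon$ (Lemma 1). Lemmas 2–4 show that, up to errors that decay like a power of $R$, only $R^{O(1)}$ scales matter. Any polynomial count will do, so crude arguments suffice. The only Fourier analysis is Parseval's identity on a cyclic group.

**Sources of ideas.** The moment expansion follows Kolmogorov–Seliverstov–Plessner and Garsia [Ga]. Testing on products of translates is akin to dependent random choice, as in [KM]. Lemma 2 is an energy increment argument, as in [Gr]. Lemma 3 combines random partitions, as in [NT], with entropy pigeonholing, as in [T].

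## 2. Notation and standard facts

Until Section 8, functions are real valued on $\mathbb Z$. Dyadic intervals are the sets $[m2^k,(m+1)2^k)\cap\mathbb Z$ with $k\ge0$, and $I,J,L$ always denote dyadic intervals. Inclusions need not be strict. We write $\mathbb E_{t\in I}$ for an average, $M$ for the dyadic maximal operator, and $e(\theta)=e^{2\pi i\theta}$. Put

$$T_I^wg(z)=\mathbb E_{t\in I}\,w(t)g(z+t),\qquad \mathcal M_x^wg=\sup_{I\ni x}T_I^{|w|}|g|.$$

We use the first formula for translates of dyadic intervals too.

The operator $T_I^w$ commutes with translations and has norm at most $\mathbb E_I|w|$ on every $\ell^s$. If $I\subset J$ and $g$ is supported in $J$, then $T_I^wg$ is supported in $|z|<|J|$. The adjoint is

$$(T_I^w)^*h=\frac1{|I|}\sum_zh(z)\,(w1_I)(\cdot-z).\tag{3}$$

If $I$ is partitioned into intervals and $L(t)$ is the part containing $t$, then

$$T_I^wg(z)=\mathbb E_{t\in I}\,T^w_{L(t)}g(z).\tag{4}$$

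We use the Hardy–Littlewood, Doob and ergodic maximal inequalities, and the following four facts.

**Fefferman–Stein inequality** [FS]. Let $1<s,B<\infty$. If functions $\phi_z$ are supported in $J$ and $\|\phi_z(t)\|_{\ell^s_z}\le a$ for every $t$, then

$$\mathbb E_{x\in J}\|M\phi_z(x)\|_{\ell^s_z}^B\lesssim_{s,B}a^B.\tag{5}$$

**Interpolation** [SW]. Let $1<b<q<\infty$. A sublinear operator with restricted weak $(b,b)$ constant $a_0$ and $\ell^\infty$ norm $a_1$ has $\ell^q$ norm $\lesssim a_0^{b/q}a_1^{1-b/q}$.

**Linearization.** Let $T_i$ be finitely many operators of the form $T_I^w$. Suppose that $\|\sum T_i^*h_i\|_n\le a|E|^{1/n}$ whenever $E$ is finite and the $h_i$ have disjoint supports with $\sum|h_i|=1_E$. Then $\max_i|T_ig|$ has weak type $(n',n')$ with constant $a$. Indeed, for finite $E\subset\{\max_i|T_ig|>\lambda\}$, suitable $h_i$ give $\lambda|E|\le\langle g,\sum T_i^*h_i\rangle$. For positive $T_i$ it suffices to consider $h_i\ge0$.

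**Information inequalities** [CT]. Write $\mathbf H$ for entropy and $\mathbf I$ for mutual information. If $U,V$ are conditionally independent given $Z$, then $\mathbf I(V;U)\le\mathbf I(V;Z)$. Pinsker's inequality says that the law of $(U,V)$ is within $\sqrt{\mathbf I(U;V)/2}$ of the product of its marginals in total variation.

**Conventions for Sections 3–7.** Fix a finite nonempty set $F\subset\mathbb Z$. Put $f=1_F$ and $T_I=T_I^f$. The parameter $R$ ranges over $2,4,8,\dots$.

- A family $\mathcal S$ of dyadic intervals is *thin* if $\sum_{I\in\mathcal S}|I|\le R^{50}|F|$. We write $\mathcal S_x=\{I\in\mathcal S:x\in I\}$.
- A statement holds for *most* $x$ if it fails for only $O(|F|/R)$ integers $x$.

Implicit constants depend only on exponents. Exceptional sets never depend on the function $g$ in the statement of a lemma. An empty maximum is zero.

## 3. Thin families

**Lemma 1.** *Let $1<q<\infty$, $\varepsilon>0$ and $1/R\le\delta<1$, and let $\mathcal S$ be thin. For most $x$, if $Mf(x)\le\delta$ then*

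$$\Big\|\max_{I\in\mathcal S_x}|T_Ig|\Big\|_q\lesssim R^\varepsilon\delta\|g\|_q\quad\text{for all }g.$$

*Proof.* Fix an integer $n\ge2$ with $n'<q$. Put $\Gamma=R^\varepsilon$, $B=1+53n/\varepsilon$ and $s=B'$.

*Step 1: one test function.* Let $g$ be the indicator of a subset of $J$. We claim that there is $W\ge0$ on $J$ with $\mathbb E_JW\lesssim1$ such that

$$\Big\|\max_{x\in I\subset J}T_Ig\Big\|_1\le\delta\big(\Gamma\|g\|_1+\Gamma^{1-B}W(x)|J|\big)\quad\text{if }x\in J,\ Mf(x)\le\delta.\tag{6}$$

We may assume $\mathbb E_Jf\le\delta$. Partition $J$ into the maximal dyadic subintervals $L$ with $\mathbb E_Lf>\delta$ and the remaining singletons. Every part has $\mathbb E_Lf\le2\delta$. Hence $\phi_z(t)=1_J(t)T_{L(t)}g(z)$ satisfies $\|\phi_z(t)\|_{\ell^s_z}\le2\delta\|g\|_1^{1/s}$.

Each $I$ in (6) is a union of parts, so $T_Ig(z)\le M\phi_z(x)$ by (4). By Hölder's inequality on $|z|<|J|$ and by (5), the left side of (6) is at most

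$$(2|J|)^{1/B}\|M\phi_z(x)\|_{\ell_z^s}\le\delta\|g\|_1^{1/s}(W(x)|J|)^{1/B}$$

for some $W$ with $\mathbb E_JW\lesssim1$. The right side equals $\delta(\Gamma\|g\|_1)^{1/s}(\Gamma^{1-B}W(x)|J|)^{1/B}$, so Young's inequality gives (6).

*Step 2: the list of test functions.* Delete the members of $\mathcal S$ that are contained in more than $R^{51}$ members. For most $x$ this does not change $\mathcal S_x$.

Let $1\le m<n$, let $\mathbf J=(J_1\subset\dots\subset J_m)$ be a chain in $\mathcal S$, and let $y\in\mathbb Z^m$ with $y_1=0$. Put

$$g_{\mathbf J,y}(t)=\prod_{i=1}^m(f1_{J_i})(t+y_i).$$

This is the indicator of a subset of $J_1$, and it vanishes unless $|y_i|<|J_i|$ for all $i$. Let $W_{\mathbf J,y}$ be given by Step 1 with $J=J_1$, and define

$$\mathcal E(x)=\sum_{m<n}\ \sum_{\mathbf J:\,x\in J_1}\frac1{|J_2|\cdots|J_m|}\sum_{y:\,|y_i|<|J_i|}W_{\mathbf J,y}(x).$$

Each $J_1$ begins at most $R^{51(m-1)}$ chains of length $m$, so $\sum_x\mathcal E(x)\lesssim R^{51n}|F|$. Thus most $x$ have $\mathcal E(x)\le R^{52n}$, and therefore

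$$\Gamma^{1-B}\mathcal E(x)\le R^{-n}\le\delta^n.$$

Fix such an $x$ with $Mf(x)\le\delta$.

*Step 3: moments of the adjoint.* Partition a finite set $E$ into sets $E_I$, $I\in\mathcal S_x$. Put

$$u_I=T_I^*1_{E_I},\qquad S_m=\sum_{J_1\subset\dots\subset J_m\text{ in }\mathcal S_x}\|u_{J_1}\cdots u_{J_m}\|_1.$$

Then $S_1\le\delta|E|$. Since $\mathcal S_x$ is totally ordered by inclusion, $\|\sum u_I\|_n^n\le n!\,S_n$. By (3),

$$u_{J_1}\cdots u_{J_m}=\frac1{|J_1|\cdots|J_m|}\sum_{z_i\in E_{J_i}}g_{\mathbf J,y}(\cdot-z_1),\qquad y_i=z_1-z_i.\tag{7}$$

Since the $E_I$ are disjoint,

$$\sum_{I\in\mathcal S_x,\ I\subset J_1}\langle u_I,g_{\mathbf J,y}(\cdot-z_1)\rangle\le\Big\|\max_{x\in I\subset J_1}T_Ig_{\mathbf J,y}\Big\|_1.$$

Insert (7) into $S_{m+1}=\sum_{\mathbf J}\sum_{I\subset J_1}\langle u_I,u_{J_1}\cdots u_{J_m}\rangle$, and apply (6) to each nonzero $g_{\mathbf J,y}$.

By (7) and positivity, the first terms of (6) add up to $\delta\Gamma S_m$. For the second terms, note that $z_1$ takes at most $|E|$ values, and that $z_1$ and $y$ determine all the $z_i$. Hence

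$$S_{m+1}\le\delta\Gamma S_m+\delta\Gamma^{1-B}\mathcal E(x)|E|\le\delta\Gamma S_m+\delta^{n+1}|E|.$$

By induction $S_n\le n(\delta\Gamma)^n|E|$. Linearization gives weak type $(n',n')$ with constant $O(\delta\Gamma)$. Interpolate with the $\ell^\infty$ bound $\delta$. ∎

## 4. Approximation by almost periodic weights

A *tag* is a pair $(J,\theta)$ with $\theta\in\mathbb R/\mathbb Z$, and its length is $|J|$. Given a finite list of tags, with repetitions allowed, call the intervals that occur in it *tagged*. Let $\Lambda_I$ list the frequencies of the tags with $J\supset I$.

A family of functions $Q_I:\mathbb Z\to[-1,1]$ is *structured* if there is a list of tags, of total length at most $R^{17}|F|$, such that:

- **(S1)** $Q_I=0$ if $\Lambda_I$ is empty, and $Q_I=Q_{\mathrm{parent}(I)}$ if $I$ is not tagged.
- **(S2)** $|Q_I(t+d)-Q_I(t)|\le\sum_{\theta\in\Lambda_I}|e(\theta d)-1|$ for all $t,d\in\mathbb Z$.

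**Lemma 2.** *There is a structured family $P_I=P_I^R$ with values in $[0,1]$ such that, for all $I$ and all $|g|\le1$,*

$$\big\|\big(|T_I^{f-P_I}g|-2/R\big)_+\big\|_2\le3R^{-3}\|g\|_2.\tag{8}$$

*Its tags have total length at most $R^8|F|$, and its distinct tagged intervals have total length at most $R^2|F|$.*

*Proof.* We work from large intervals to small ones, starting with $P=0$. An interval $I$ of length $\ell$ inherits $P$ from its parent. Let $r$ be the $2\ell$-periodic function equal to $f-P$ on $I$ and to $0$ on $I+\ell$. Write

$$r(t)=\sum_\theta\hat r(\theta)e(\theta t),\qquad \sum_\theta|\hat r(\theta)|^2=\frac1{2\ell}\sum_I|f-P|^2\le1.$$

Split $r=r^\sharp+r^\flat$, where $r^\sharp$ collects the terms with $|\hat r(\theta)|>R^{-3}$. Then $r^\sharp$ is real and has at most $R^6$ terms.

If the mean square of $r^\sharp$ over a period exceeds $R^{-2}$, we *update*: replace $P$ by $\min(1,\max(0,P+r^\sharp))$, and add a tag $(I,\theta)$ for each frequency of $r^\sharp$. We repeat this until no update is possible, and call the result $P_I$. No update occurs while $\ell\ge R^2|F|$, so the process has a starting scale.

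Property (S1) is clear. Property (S2) holds because $|\hat r|\le1$ and truncation is $1$-Lipschitz.

After an update, $|f-P|\le|r^\flat|$ on $I$. By Parseval, $\sum_I|f-P|^2$ has dropped by at least $2\ell R^{-2}$. The sum of these energies over all intervals of the current scale starts at $|F|$, and it is unchanged when we pass to children. So the updated intervals, counted with multiplicity, have total length at most $R^2|F|$. This gives termination and both length bounds.

To prove (8), use the final $r$. Let $Z$ be a dyadic interval of length $\ell$, and let $Z'\supset Z+I$ be the interval of length $2\ell$ with the same left endpoint as $Z+I$. Let $\tilde g$ be the $2\ell$-periodic extension of $g|_{Z'}$. For $z\in Z$,

$$T_I^{f-P_I}g(z)=\frac1\ell\sum_{t\bmod2\ell}r(t)\tilde g(z+t).$$

The contribution of $r^\sharp$ is at most $2/R$ pointwise, by Cauchy–Schwarz. The contribution of $r^\flat$ has $\ell^2(Z)$ norm at most $2R^{-3}\|g\|_{\ell^2(Z')}$, by Parseval. Square and sum over $Z$, noting that the sets $Z'$ cover each integer twice. ∎

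The differences $D_I=D_I^R=P_I^{2R}-P_I^R$ are also structured at parameter $R$. To see this, join the two lists of tags and use $R^8+(2R)^8\le R^{17}$.

## 5. Structured weights need only a thin family

A *Doob operator* will mean a sublinear operator $\beta$, monotone on nonnegative functions, such that $\beta h\ge|h|$, $\beta1=1$, and $\|\beta h\|_q\le q'\|h\|_q$ for all $1<q<\infty$.

**Lemma 3.** *For each structured family $(Q_I)$ there is a thin family $\mathcal S$ with the following property. For most $x$ there is a Doob operator $\beta$ such that, for all $|g|\le1$,*

$$\sup_{I\ni x}|T_I^{Q_I}g|\le4\beta\Big(\max_{I\in\mathcal S_x}|T_I^{Q_I}g|\Big)+O(1/R).$$

*Proof. Step 1: critical scales.* Let $\Lambda$ be a list of at most $R^{18}$ frequencies. Choose independent uniform $\omega_\theta\in\mathbb R/\mathbb Z$, one for each entry, and colour the integers by

$$\chi(t)=\big(\lfloor R^{19}\{\theta t+\omega_\theta\}\rfloor\big)_{\theta\in\Lambda}.$$

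The law of this random colouring is translation invariant.

Let $V$ be uniform on $[0,2^k)$ and independent of $\omega$, and put $H_k=\mathbf H(\chi(V)\mid\omega)$. For $j\le k$, let $\bar V$ be $V$ rounded down to a multiple of $2^j$. Translation invariance gives $\mathbf H(\chi(V)\mid\bar V,\omega)=H_j$. Since $\bar V$ is independent of $\omega$,

$$H_k-H_j=\mathbf I\big(\bar V;(\chi(V),\omega)\big)\ge0.\tag{9}$$

Call $k$ *critical* for $\Lambda$ if $k=0$ or $\lfloor R^2H_{k+1}\rfloor>\lfloor R^2H_k\rfloor$. Since $0\le H_k\le19R^{18}\log R$, at most $R^{24}$ values of $k$ are critical.

*Step 2: the family $\mathcal S$.* Mark $I$ if either

- $I$ is the parent of a tagged interval, or
- $0<|\Lambda_I|\le R^{18}$ and $\log_2|I|$ is critical for $\Lambda_I$.

Group the intervals of the second kind by the smallest tagged $J\supset I$. Within a group $\Lambda_I=\Lambda_J$, so the group has total length at most $R^{24}|J|$. Thus the marked intervals have total length at most $R^{42}|F|$.

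Let $\mathcal S$ consist of all $J$ that contain a marked $I$ with $|J|\le R^2|I|$. Its total length is at most $2R^{44}|F|$, so it is thin.

*Step 3: the operator $\beta$.* Let $I_k$ be the dyadic interval of length $2^k$ containing $x$, and put $\Lambda_k=\Lambda_{I_k}$. These lists decrease with $k$, and most $x$ have $|\Lambda_0|\le R^{18}$. Fix such an $x$. By (S1) we may assume that $\Lambda_0$ is nonempty, and we need only consider $k\le K$, where $\Lambda_K$ is the last nonempty list.

Choose $\omega$ for $\Lambda_0$, and an independent uniform integer $a\in[0,2^{K+1})$. Partition the integers $t$ according to their $\Lambda_k$-colour and the value of $\lfloor(t+a)/2^{k+1}\rfloor$. These partitions become coarser as $k$ increases. Let $A_k$ average over the cells of the $k$th partition, and put

$$\beta h=\mathbb E_{\omega,a}\max\big(|h|,A_0|h|,\dots,A_K|h|\big).$$

By the inequalities of Doob and Minkowski, $\beta$ is a Doob operator.

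Fix $k$, and let $\chi$ be the $\Lambda_k$-colouring. Let $U$ be uniform on $[0,2^{k+1})$ and independent of $\omega$. Given $(U,\omega)$, let $V$ be uniform among the points of $[0,2^{k+1})$ with $\chi(V)=\chi(U)$. The position of any $z$ in its shifted grid interval is distributed like $U$. So translation invariance gives

$$\mathbb E|h(z+V-U)|=\mathbb E_{\omega,a}A_k|h|(z)\le\beta h(z).\tag{10}$$

Note that $(V,\omega)$ has the same law as $(U,\omega)$, and that $U,V$ are conditionally independent given $(\chi(V),\omega)$.

*Step 4: the estimate.* If $I_k\in\mathcal S$ there is nothing to prove. Otherwise let $j\le k$ be largest with $I_j$ marked; it exists because $I_0$ is marked. Then $2^k>R^22^j$. Let $J\ni x$ have length $R2^j$, so that $J\in\mathcal S_x$ and $|J|\le|I_k|/R$.

None of $I_{j+1},\dots,I_k$ is marked. Hence $Q_I$ and $\Lambda_I$ are constant along $I_j,\dots,I_k$, and $H_{k+1}-H_{j+1}<R^{-2}$ for this common list. Write $Q=Q_J=Q_{I_k}$, fix $z$, and put

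$$\Phi(d)=|T_{J+d}^Qg(z)|.$$

Then $0\le\Phi\le1$ and $|\Phi(d)-\Phi(d')|\le2|d-d'|/|J|$. Let $V'$ be an independent uniform point of $[0,2^{k+1})$. We make three comparisons.

First, since $|J|\le|I_k|/R$,

$$\mathbb E_{d\in I_k-x}T_{J+d}^Qg(z)=\mathbb E_{t\in J}T_{I_k+t-x}^Qg(z)=T_{I_k}^Qg(z)+O(1/R).$$

Also $\mathbb P(V'-U=d)\ge2^{-k}/4$ for $|d|<2^k$. Therefore

$$|T_{I_k}^Qg(z)|\le4\,\mathbb E\Phi(V'-U)+O(1/R).$$

Second, round $V$ and $V'$ down to multiples of $2^{j+1}$. This changes $\Phi(V-U)$ and $\Phi(V'-U)$ by at most $4/R$. By conditional independence and (9), the rounded variable $\bar V$ satisfies $\mathbf I(\bar V;U)\le H_{k+1}-H_{j+1}<R^{-2}$. So Pinsker's inequality gives

$$\mathbb E\Phi(V'-U)=\mathbb E\Phi(V-U)+O(1/R).$$

Third, $U$ and $V$ have the same colour. So for $d=V-U$, (S2) gives $|Q(t+d)-Q(t)|\le2\pi/R$ for all $t$. Hence

$$\Phi(V-U)=|T_J^Qg(z+V-U)|+O(1/R).$$

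Combine the three comparisons and apply (10) with $h=T_J^Qg$. ∎

## 6. The differences are small

**Lemma 4.** *Let $\mathcal S$ be thin. For most $x$,*

$$\Big\|\max_{I\in\mathcal S_x}|T_I^{D_I}g|\Big\|_3\lesssim R^{-1/3}\|g\|_3\quad\text{for all }g.$$

*Proof.* We repeat the argument of Lemma 1 with second moments. The test functions are $g_J=D_J1_J$, $J\in\mathcal S$. We claim that, for most $x$,

$$\Big\|\max_{x\in I\subset J}|T_I^{D_I}g_J|\Big\|_1\lesssim|J|/R\quad\text{for all }J\in\mathcal S_x.\tag{11}$$

We have $D_I=(f-P_I^R)-(f-P_I^{2R})$. It suffices to prove (11) with $T_I^{f-P_I}$ in place of $T_I^{D_I}$, because the same argument applies at parameter $2R$.

Let $\mathcal L$ consist of all singletons and all parents of intervals tagged for $(P_I)$. Every $I$ is partitioned by the maximal members $L$ of $\mathcal L$ contained in it. These satisfy $P_L=P_I$ by (S1): if some $L'$ with $L\subset L'\subsetneq I$ were tagged, its parent would contradict maximality.

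By Lemma 2, most $x$ lie in at most $R^3$ parents of tagged intervals. For such $x$ and any $I\ni x$, every part of $I$ belongs to

$$\mathcal L'=\{L\in\mathcal L:\ L\text{ has at most }R^3\text{ strict ancestors in }\mathcal L\},$$

because its strict ancestors in $\mathcal L$ contain $I$. For $J\in\mathcal S$ put

$$\phi_z(t)=1_J(t)\max_{t\in L\in\mathcal L'}\big(|T_L^{f-P_L}g_J(z)|-2/R\big)_+.$$

By (4), for these $x$ and $x\in I\subset J$,

$$|T_I^{f-P_I}g_J(z)|\le2/R+M\phi_z(x).$$

Each $t$ lies in at most $R^3+1$ members of $\mathcal L'$, so (8) gives $\|\phi_z(t)\|_{\ell^2_z}\lesssim R^{-3/2}|J|^{1/2}$. By (5) with $B=102$, we have $\|M\phi_z(x)\|_{\ell^2_z}\le R^{-1}|J|^{1/2}$ for all but $O(R^{-51}|J|)$ points $x\in J$. Summed over $J\in\mathcal S$, these exceptions number $O(|F|/R)$. Cauchy–Schwarz on $|z|<|J|$ now gives (11).

Fix $x$ satisfying (11). Let $\sum_{I\in\mathcal S_x}|h_I|=1_E$ and $u_I=(T_I^{D_I})^*h_I$. By (3), $u_J=|J|^{-1}\sum_zh_J(z)g_J(\cdot-z)$. Therefore, with $I,J$ ranging over $\mathcal S_x$,

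$$\Big\|\sum_Iu_I\Big\|_2^2\le2\sum_J\sum_{I\subset J}|\langle h_I,T_I^{D_I}u_J\rangle|\le2\sum_J\Big\|\max_{I\subset J}|T_I^{D_I}u_J|\Big\|_1\lesssim\sum_J\frac{\|h_J\|_1}R=\frac{|E|}R.$$

Linearization gives weak type $(2,2)$ with constant $O(R^{-1/2})$. Interpolate with the $\ell^\infty$ bound $1$. ∎

## 7. All scales

**Proposition 5.** *Let $b>1$ and $0<\delta<1$. For all but $O(|F|/\delta)$ integers $x$, we have $Mf(x)\le\delta$ and*

$$|\{\mathcal M_x^f1_G>\lambda\}|\lesssim\delta\lambda^{-b}|G|\quad\text{for all finite }G\text{ and all }\lambda>0.$$

*Proof.* Choose $q>1$ and $\varepsilon>0$ with $q(1+3\varepsilon)=b$. For every $R$, apply Lemma 3 to $(D_I^R)$ and Lemma 4 to the resulting thin family. For every $R\ge1/\delta$, also apply Lemma 3 to $(P_I^R)$ and Lemma 1 to the resulting thin family.

The exceptional sets have total size $\lesssim\sum_R|F|/R=|F|$. Discard them, together with the at most $|F|/\delta$ points where $Mf>\delta$. Fix a remaining $x$ and put $g=1_G$.

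By (8), $T_I^{f-P_I^R}g\to0$ pointwise as $R\to\infty$. Hence $T_I^{f-P_I^R}g$ is the sum of $T_I^{D_I^{R'}}g$ over $R'=R,2R,4R,\dots$. Summing the bounds from Lemmas 3 and 4 gives

$$\sup_{I\ni x}|T_I^{f-P_I^R}g|\le O(1/R)+\Psi,\qquad\Psi\ge0,\quad\|\Psi\|_3^3\lesssim|G|/R.\tag{12}$$

Use (12) to replace $f$ by $P_I^R$, then Lemma 3 to pass to the thin family $\mathcal S$, and then (12) again to restore $f$. This yields

$$\mathcal M_x^fg\le C/R+4\beta\Big(\max_{I\in\mathcal S_x}T_Ig\Big)+5\beta\Psi$$

with a constant $C\ge1$.

Since $\mathcal M_x^fg\le\delta$, we may assume $\lambda<\delta$. Take $R$ with $3C\lambda^{-3}\le R<6C\lambda^{-3}$. Then $R\ge1/\delta$ and $C/R\le\lambda/3$. Lemma 1, (12) and Chebyshev's inequality give

$$|\{\mathcal M_x^fg>\lambda\}|\lesssim\Big(\frac{R^\varepsilon\delta}\lambda\Big)^q|G|+\frac{|G|}{R\lambda^3}\lesssim(\delta^q\lambda^{-b}+1)|G|\lesssim\delta\lambda^{-b}|G|.\qquad∎$$

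## 8. Proof of the Theorem

Let $1<p,q<\infty$ and fix $1<b<\min(p,q)$.

**Interpolation.** At each $x$ given by Proposition 5, the operator $\mathcal M_x^{1_F}$ has restricted weak $(b,b)$ constant $O(\delta^{1/b})$. Its $\ell^\infty$ norm is at most $\delta\le\delta^{1/b}$. Interpolating in $g$ gives

$$\big|\{x:\|\mathcal M_x^{1_F}\|_{q\to q}>C\delta^{1/b}\}\big|\lesssim|F|/\delta.$$

The Hardy–Littlewood inequality gives $\|\mathcal M_x^f\|_{q\to q}\lesssim\|f\|_\infty$ for every $f$. In particular, for large $C$ the last display also holds for $\delta\ge1$. Thus the sublinear operator $f\mapsto\|\mathcal M_x^f\|_{q\to q}$ has restricted weak type $(b,b)$ and is bounded on $\ell^\infty$. Interpolation and monotone convergence give

$$\big\|\,\|\mathcal M_x^f\|_{q\to q}\big\|_{\ell^p_x}\lesssim\|f\|_p\quad\text{for all }f\in\ell^p.\tag{13}$$

**Removing the dyadic grid.** For a sequence $w=(w_n)_{n\ge1}$, let $[w]$ be the norm on $\ell^q(\mathbb Z)$ of the operator

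$$g\mapsto\sup_N\frac1N\sum_{n=1}^N|w_ng(\cdot+n)|.$$

First restrict to $N\le2^{K-2}$, and let $a$ be a uniform integer in $[0,2^K)$. Choose $k$ with $2N\le2^k<4N$. With probability at least $1/2$, the points $x+a,\dots,x+a+N$ lie in one dyadic interval of length $2^k$. So

$$\frac1N\sum_{n=1}^N|f(x+n)g(z+n)|\le8\,\mathbb E_a\,\mathcal M_{x+a}^{f(\cdot-a)}g(z-x-a).$$

Apply Minkowski's inequality and (13), and let $K\to\infty$. We get

$$\big\|[(f(x+n))_n]\big\|_{\ell^p_x}\lesssim\|f\|_p.\tag{14}$$

**Proof of (1).** This is Calderón's transference [C]. Restrict all suprema to $N\le N_0$. Apply the definition of $[w]$ to the orbit segment $(g(\sigma^ny))_{1\le n\le K+N_0}$, and apply (14) to $(f(\tau^nx))_{1\le n\le K+N_0}$, both extended by zero. Integrate, divide by $K$, and let $K\to\infty$ and then $N_0\to\infty$. This gives

$$\Big\|\sup_N\frac1N\sum_{n=1}^N|w_n\,g\circ\sigma^n|\Big\|_{L^q(Y)}\le[w]\,\|g\|_q,\qquad\big\|[(f(\tau^nx))_n]\big\|_{L^p_x}\lesssim\|f\|_p.\tag{15}$$

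Together these prove (1).

**Proof of (2).** For $h>0$ put $\rho_h(x)=[(f(x+nh))_n]$. Integrating (14) over the cosets of $h\mathbb Z$ gives $\|\rho_h\|_{L^p(\mathbb R)}\lesssim\|f\|_p$. Also

$$\frac1{Nh}\int_0^{Nh}|f(x+y)g(z+y)|\,dy=\frac1h\int_{-h}^0\frac1N\sum_{n=1}^N|f(x+u+nh)g(z+u+nh)|\,du.$$

By Minkowski's inequality and integration over cosets, the supremum over $N$ has $L^q_z$ norm at most $\|g\|_q\,h^{-1}\int_{-h}^0\rho_h(x+u)\,du$. Take the supremum over $g$ and the $L^p_x$ norm, and let $h=2^{-j}\downarrow0$ by monotone convergence. Reflection handles $y<0$.

**Proof of $\mathrm{RT}(p,q)$.** On probability spaces we may assume $p,q<\infty$. Put $f_j=f1_{\{|f|\le j\}}$ and

$$\eta_j(x)=[((f-f_j)(\tau^nx))_n].$$

The functions $\eta_j$ decrease, and they tend to $0$ in $L^p$ by (15). Hence they tend to $0$ almost everywhere. Let $X_0$ be the set of $x$ for which $\eta_j(x)\to0$ and the conclusion of Bourgain's $\mathrm{RT}(\infty,\infty)$ holds for every $f_j$. It has full measure.

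Fix $x\in X_0$, a system $Y$ and $g\in L^q(Y)$. The averages with weights $f_j(\tau^nx)$ converge almost everywhere for every bounded function on $Y$. Since these weights are bounded, the maximal ergodic theorem extends the convergence to $g$. By (15), the limiting oscillation of

$$\frac1N\sum_{n=1}^Nf(\tau^nx)g(\sigma^ny)$$

therefore has $L^q_y$ norm at most $2\eta_j(x)\|g\|_q$ for every $j$. So it vanishes almost everywhere. ∎
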